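\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\Zb}{\mathbf{Z}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\ep}{\epsilon}

\begin{document}

\begin{center}
{\Large\bf Content products and vertical Vafa--Witten invariants\\[4pt] in all ranks}
\end{center}
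\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
The vertical part of the refined $SU(r)$ Vafa--Witten partition function of a surface with $p_g>0$ is governed by finitely many universal series. We compute these for every rank $r$. Specializing both alphabets of a Cauchy-type kernel to the contents of Young diagrams gives a weight generating function whose content products sum to the equation of a spectral curve. At the relevant parameter values this is an elliptic curve with $r-1$ nodes, and the universal series are expressed through theta functions evaluated at the nodes. For $r=3$ this proves the formula conjectured by G\"ottsche and Kool for the monopole branch. For every $r$ it shows that the unrefined vertical partition function is a meromorphic modular form, of the predicted weight, for a congruence subgroup.
\end{abstract}

\tableofcontents

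\section{Introduction: vertical Vafa--Witten invariants}

An algebro-geometric definition of the $SU(r)$ partition function of Vafa and Witten \cite{VW} for a projective surface $S$ was given by Tanaka and Thomas \cite{TT}, and refined by Thomas \cite{Th}. It is a sum over the components of a $\Cb^*$-fixed locus of Higgs pairs, and S-duality predicts that it is modular of weight $-e(S)/2$. The components on which the sheaf splits into $r$ weight spaces of rank one are called \emph{vertical}. When $p_g(S)>0$ and $r$ is prime, they give the whole contribution of the monopole branch \cite{Th}. Using the work of Gholampour and Thomas \cite{GT}, Laarakker \cite{L1,L2} expressed their contribution through the Seiberg--Witten invariants of $S$ and universal series $A$, $B$, $C_{ij}$ depending only on $r$. The series $A$ is known from K3 surfaces. The problem is to find the others.

Closed formulae were conjectured for $r=2$ in \cite{VW,GK}, for $r=3$ by G\"ottsche and Kool \cite{GK}, and for $r=4,5$ by G\"ottsche, Kool and Laarakker \cite{GKL}. They were checked to finite order in \cite{L1,GKL}. The closest work to ours is that of Arbesfeld, Kool and Lim \cite{AKL}. They expressed the universal series through $\chi_y$-genera of moduli spaces of framed sheaves and derived symmetry and blow-up relations among them, which suffice to prove the formula for $r=2$. To our knowledge, neither a formula nor modularity has been proved for any $r\ge3$. In the following we determine the series for all $r$, including their dependence on the refinement parameter.

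The method has a parallel in the theory of weighted Hurwitz numbers \cite{GH,Ha}. There, one alphabet of the Cauchy or Macdonald kernel is replaced by Jucys--Murphy elements, while the other defines a weight generating function. The resulting central elements have content products as eigenvalues, and these, with a lattice shift and a vacuum factor, are the coefficients of a hypergeometric $\tau$-function. We let the second alphabet consist of contents as well, namely those of the Young diagrams labelling fixed points in Hilbert schemes. The weight generating function then records the integrals to be computed, and the sum of its shifted content products is an infinite product which determines them.

Several ingredients are known in gauge theory. The pole cancellation in Lemma~\ref{qq} is Nekrasov's $qq$-character identity \cite{Ne}. Its limit, and the product formula, go back to Nekrasov and Pestun \cite{NP}. The resulting curve is the Seiberg--Witten curve of the theory with adjoint matter \cite{DW,DP,NO}, whose degenerations to unramified covers of an elliptic curve were described by Donagi and Witten \cite{DW}. We prove these facts in the form in which they are needed. The new step is an explicit solution near the degenerate curve, which gives the universal series.

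The formulae are derived in Section~\ref{general} and stated in Theorem~\ref{main}. Section~\ref{examples} treats specializations. We recover the case $r=2$, prove the G\"ottsche--Kool formula for $r=3$ (Theorem~\ref{rank3}), and prove modularity in all ranks (Theorem~\ref{modular}). The other components of the fixed locus are not treated, so the full S-duality transformation, which involves them, is not proved here. We have also not carried out the comparison with the continued fraction expressions of \cite{GKL} for $r=4,5$.

\section{Content products, spectral curves and the universal series}
\label{general}

\subsection{The vertical partition function}

Fix $r\ge2$ and put
\[
p=q^r,\qquad y=e^m,\qquad [v]=e^{v/2}-e^{-v/2},\qquad \{k\}=\frac{[km]}{[m]},\qquad D=q\frac{d}{dq}.
\]
The coefficients of the universal series are rational in $y^{1/2}$, so we may take $m>0$ when convenient. The unrefined invariants are the values at $y=1$.

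Let $S$ be a smooth complex projective surface, with canonical class $K$ and $\chi=\chi(\mathcal O_S)$. Let $L=(L_0,\dots,L_{r-1})$ be line bundles, written additively, and set
\begin{equation}
\beta_i=L_{i-1}-L_i,\qquad s_i=\beta_i-K/2,\qquad 1\le i\le r-1.
\end{equation}
On $S^{[\mathbf n]}=S^{[n_0]}\times\dots\times S^{[n_{r-1}]}$, with universal ideal sheaves $\II_i$, define
\[
\TT_{ij}=R\Gamma(L_i-L_j)-R\mathcal{H}om_\pi(\II_j\otimes L_j,\II_i\otimes L_i),
\]
where $\pi$ is the projection along $S$. This class has rank $n_i+n_j$, and its Chern classes vanish above the rank \cite{CO}. Write $[\TT_{ij}]_z=\prod_v[z+v]$, the product being over its Chern roots. For $a=(a_0,\dots,a_{r-1})$ and $a_{ij}=a_i-a_j$, let
\begin{equation}
\mathsf I_{S,L}(a)=\sum_{\mathbf n}q^{|\mathbf n|}\int_{S^{[\mathbf n]}}\widehat A(S^{[\mathbf n]})\,
\frac{\prod_{i,j}[\TT_{ij}]_{a_{ij}-m}}{\prod_{i\ne j}[\TT_{ij}]_{a_{ij}}}.
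\label{hilb}
\end{equation}
We denote by $\mathsf I_{S,L}$ its value at $a^\circ=(0,-m,\dots,-(r-1)m)$, and put
\begin{equation}
\mathsf N_L=q^{-\frac1{2r}\sum_{i<j}(L_i-L_j)^2}\prod_{j-i\ne0,1}\left(\frac{\{j-i\}}{\{j-i-1\}}\right)^{\chi(L_i-L_j)}.
\end{equation}

Suppose now that $H_1(S,\Zb)=0$ and $p_g(S)>0$. The Seiberg--Witten invariant $\SW(\beta)=\deg[\,|\beta|\,]^{\rm vir}$ is nonzero for finitely many $\beta\in H^2(S,\Zb)$, and these classes satisfy
\begin{equation}
\beta^2=\beta K,\qquad \SW(K-\beta)=(-1)^\chi\SW(\beta).
\label{sw}
\end{equation}
Let $\mathrm{VW}^{\rm vert}(c_1,c_2)$ be the vertical contribution to the refined invariant of \cite{Th}, and let $\mathrm{vd}=2rc_2-(r-1)c_1^2-(r^2-1)\chi$. Omitting a conventional factor $1/r$, the \emph{vertical partition function} is
\[
\mathsf Z_{S,c_1}=q^{-\frac{\chi}{2r}+\frac{rK^2}{24}}\sum_{c_2}(-1)^{\rm vd}q^{\frac{\rm vd}{2r}}\,\mathrm{VW}^{\rm vert}(c_1,c_2).
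\]
We use the following results, rewritten in the present notation.

\begin{theorem}[Gholampour--Thomas \cite{GT}, Laarakker \cite{L1,L2}]
\label{known}
If $H_1(S,\Zb)=0$ and $p_g(S)>0$, then
\[
\mathsf Z_{S,c_1}=q^{-re(S)/24}\sum_{\beta}\ \prod_{i=1}^{r-1}\SW(K-\beta_i)\ \mathsf N_L\,\mathsf I_{S,L},
\]
where the sum is over $\beta\in H^2(S,\Zb)^{r-1}$ with $\sum_i i\beta_i\equiv c_1 \bmod r$. For arbitrary $S$ and $L$, the series $\log\mathsf I_{S,L}$ is a universal linear combination of $\chi$, $K^2$, $\beta_iK$ and $\beta_i\beta_j$. For a K3 surface,
\[
\mathsf I_{S,0}=\prod_{n\ge1}(1-p^n)^{-20}(1-p^ny^r)^{-2}(1-p^ny^{-r})^{-2}.
\]
\end{theorem}

The factor $\mathsf N_L$ is elementary.

\begin{lemma}
\label{leading}
If $\beta_i^2=\beta_iK$ for all $i$, then up to the $K^2$-th power of a universal monomial in $q$,
\[
\mathsf N_L=\{r\}^{-\chi}\prod_{i<j}\left(q^{-\frac{i(r-j)}r}\frac{\{j\}\{r-i\}}{\{r\}\{j-i\}}\right)^{s_is_j}
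\prod_i\left(q^{-\frac{i(r-i)}2}\frac{\{i\}^i\{r-i\}^{r-i}}{\{r\}^r}\right)^{s_iK/2}.
\]
\end{lemma}

\begin{proof}
The hypothesis says that $s_i^2=K^2/4$. Let $l(d)=\log\{d\}$, $l(0)=0$, $l_1(d)=d\,l(d)$, and let $\Delta$ be the central second difference. For $d=j-i>0$ we have $L_i-L_j=\sigma+dK/2$, with $\sigma=s_{i+1}+\dots+s_j$. By Riemann--Roch, the pairs $(i,j)$ and $(j,i)$ together contribute
\[
-\tfrac1{2r}(\sigma^2+d\,\sigma K)\log q-\Delta l(d)\,(\chi+\tfrac12\sigma^2)-\tfrac12\Delta l_1(d)\,\sigma K
\]
to $\log\mathsf N_L$, apart from a multiple of $K^2$. Now sum, using $\sum_{i<j}\Delta l(j-i)=l(r)$, $\sum_{i<k\le j}(j-i)=rk(r-k)/2$ and, for $k\le k'$,
\[
\sum_{i<k,\ j\ge k'}\Delta f(j-i)=f(r)-f(r-k)-f(k')+f(k'-k).\qedhere
\]
\end{proof}

Replacing $\beta_iK$ by $\beta_i^2$, we define the \emph{universal series} by
\begin{equation}
(-1)^{(r-1)\chi}q^{-re(S)/24}\,\mathsf N_L\mathsf I_{S,L}=A^\chi B^{K^2}\prod_{i\le j}C_{ij}^{\beta_i\beta_j}.
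\label{defABC}
\end{equation}
The $C_{ij}$ have positive leading coefficients for $m>0$. With the same range of summation as before,
\begin{gather}
\mathsf Z_{S,c_1}=A^\chi B^{K^2}\sum_\beta\ \prod_i\SW(\beta_i)\prod_{i\le j}C_{ij}^{\beta_i\beta_j},\label{Zuniv}\\
A=\frac{(-1)^{r-1}}{\{r\}\,p^{1/2}}\prod_{n\ge1}\frac1{(1-p^n)^{10}(1-p^ny^r)(1-p^ny^{-r})}.
\end{gather}

\subsection{Contents and the local partition function}

Introduce parameters $\ep_1,\ep_2$, and put $\ep_3=m$, $\ep_4=-\ep_1-\ep_2-m$, $\ep_{kl}=\ep_k+\ep_l$. Let $\lambda=(\lambda_0,\dots,\lambda_{r-1})$ be a tuple of Young diagrams. A box $(k,l)\in\lambda_i$, with $k,l\ge0$, has \emph{content} $c=a_i+k\ep_1+l\ep_2$. Define the virtual characters
\begin{gather}
E_\lambda=\sum_ie^{a_i}-(1-e^{\ep_1})(1-e^{\ep_2})\sum_{c\in\lambda}e^c=\sum_{c\ \rm addable}e^c-\sum_{c\ \rm removable}e^{c+\ep_{12}},\label{corners}\\
T_\lambda=\frac{E_\emptyset^*E_\emptyset-E_\lambda^*E_\lambda}{(1-e^{\ep_1})(1-e^{\ep_2})},
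\end{gather}
where $*$ reverses the signs of the exponents. We call the exponents on the right of (\ref{corners}) the \emph{corners} of $\lambda$. Different corners of one diagram lie on different diagonals. Writing $\eb(\sum\pm e^v)=\prod[v]^{\pm1}$, let
\[
w_\lambda=\frac{\eb(e^{-m}T_\lambda)}{\eb(T_\lambda)},\qquad
\ZZ(\ep_1,\ep_2,a)=\sum_\lambda q^{|\lambda|}w_\lambda,\qquad
\langle f\rangle=\ZZ^{-1}\sum_\lambda q^{|\lambda|}w_\lambda f(\lambda).
\]
For a toric surface, localization expresses the equivariant version of (\ref{hilb}) as a product of factors $\ZZ$, one for each fixed point of $S$. In each factor $\ep_1,\ep_2$ are the cotangent weights, and $a_i$ is shifted by the weight of $L_i$.

Write the contribution of $\lambda_i$ to $E_\lambda$ as $e^{a_i}\sum_k\kappa_{ik}$, with $\kappa_{ik}$ of degree $k$ in $\ep_1,\ep_2$. Thus
\begin{equation}
\kappa_{i0}=1,\qquad\kappa_{i1}=0,\qquad\kappa_{i2}=-\ep_1\ep_2|\lambda_i|.
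\label{kappa}
\end{equation}
Let $\RR=\Qb[y^{\pm1/2},e^{\pm a_i/2},[a_{ij}]^{-1}]$.

\begin{lemma}
\label{factor}
If $f$ is a power series in the $\kappa_{ik}$ with $k\ge2$, then $\langle f\rangle\in\RR[[\ep_1,\ep_2,q]]$. Its value $\langle f\rangle_0$ at $\ep_1=\ep_2=0$ satisfies $\langle fg\rangle_0=\langle f\rangle_0\langle g\rangle_0$. Only finitely many monomials of $f$ contribute to each power of $q$ in $\langle f\rangle_0$.
\end{lemma}

\begin{proof}
Take $S=\Pb^2$, $L=0$ and a fixed point $o\in S$. Insert in (\ref{hilb}) the class obtained from $f$ by replacing $\kappa_{ik}$ with $\mathrm{ch}_k(\II_i|_o)$, and divide by $\mathsf I_{S,0}(a)$. By localization the result is $\langle f\rangle$. Since $S^{[\mathbf n]}$ is compact, this is a power series in $\ep_1,\ep_2$, whose constant term is given by nonequivariant integrals. The first and last claims follow.

If $f$ is inserted at $o$ and $g$ at another fixed point, localization gives the product of the two averages, each formed with the weights at its own point. Nonequivariantly the point of insertion is immaterial, which gives the second claim.
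\end{proof}

Let $F=\ep_1\ep_2\log\ZZ$. Since $DF=-\sum_i\langle\kappa_{i2}\rangle$, it is a symmetric power series in $\ep_1,\ep_2$. We expand it at fixed $\mu=m+\ep_{12}/2$:
\begin{equation}
F=F_0(a,\mu)+\ep_{12}F_1(a,\mu)+O(\ep^2).
\end{equation}
The relation $T_\lambda^*=e^{\ep_{12}}T_\lambda$ shows that $w_\lambda$ is symmetric in $\ep_3,\ep_4$. Hence $F_0$ and $F_1$ are even in $\mu$. They are also invariant under permutations and simultaneous translations of the $a_i$. Finally,
\begin{equation}
\log\mathsf I_{S,L}=\int_SF,
\label{global}
\end{equation}
where $\ep_1,\ep_2$ are replaced by the Chern roots of $\Omega_S$ and $a_i$ by $a_i^\circ+c_1(L_i)$. This holds for toric surfaces by localization. It then holds in general by Theorem~\ref{known}, because the Chern numbers of toric examples span all possible ones (cf.\ \cite{EGL}).

\subsection{The weight generating function and its spectral curve}

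Let $\nu$ be a further Young diagram, whose boxes have contents $c'=k\ep_3+l\ep_4$. Primes on $E$, $w$, $Y$, $G$ denote the rank one objects with $a_0=0$ and with $(\ep_1,\ep_2)$, $(\ep_3,\ep_4)$ interchanged. Define
\[
Y_\lambda(z)=\eb(e^zE_\lambda^*),\qquad
G_\lambda(z)=\frac{Y_\lambda(z-\ep_3)Y_\lambda(z-\ep_4)}{Y_\lambda(z)Y_\lambda(z-\ep_{34})}.
\]
The Cauchy-type kernel formed from the two sets of corners is a content product in either diagram:
\begin{equation}
\Pi_{\lambda\nu}(z):=\eb(e^{z+\ep_{12}}E_\lambda^*E'_\nu)
=Y_\lambda(z+\ep_{12})\prod_{c'\in\nu}G_\lambda(z+c')
=\Pi_{\emptyset\nu}(z)\prod_{c\in\lambda}G'_\nu(c-z).
\label{kernel}
\end{equation}

\begin{lemma}[cf.\ \cite{Ne}]
\label{qq}
For every $n$, the sum $\sum_{|\lambda|+|\nu|=n}w_\lambda w'_\nu\,\Pi_{\lambda\nu}(z)$ is $e^{-rz/2}$ times a polynomial in $e^z$ of degree at most $r$.
\end{lemma}

\begin{proof}
Each term is $e^{-rz/2}$ times a rational function of $e^z$, and is $O(e^{r|\mathrm{Re}\,z|/2})$. So it suffices to show that the poles cancel for generic parameters. Adding a box $c$ to $\lambda$ changes $T_\lambda$ by
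\[
e^cE_\lambda^*+e^{-c-\ep_{12}}E_\lambda-(1-e^{-\ep_1})(1-e^{-\ep_2}).
\]
The zero exponents in the first and last terms cancel, and we get
\begin{equation}
\frac{w_{\lambda+c}}{w_\lambda}=\gamma\Res_{z=c}G_\lambda(z),\qquad
\gamma=\frac{[\ep_{12}][\ep_{13}][\ep_{23}]}{[\ep_1][\ep_2][\ep_3][\ep_4]}.
\label{ratio}
\end{equation}
The same formula holds for $w'$, with the same $\gamma$.

Since corners lie on different diagonals, different pairs of corners give different factors of $\Pi_{\lambda\nu}$. All poles are therefore simple, and each comes from an addable box of one of $\lambda,\nu$ and a removable box of the other. They occur in pairs: if $c$ is addable to $\lambda$ and $c'$ to $\nu$, then both $\Pi_{\lambda,\nu+c'}$ and $\Pi_{\lambda+c,\nu}$ have a pole at $z=c-c'$, where $\Pi_{\lambda\nu}$ is regular. By (\ref{kernel}) and (\ref{ratio}), their weighted residues are
\[
\pm\,\gamma\,w_\lambda w'_\nu\,\Pi_{\lambda\nu}(c-c')\,\Res_{c}G_\lambda\,\Res_{c'}G'_\nu,
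\]
with opposite signs.
\end{proof}

Define the limiting \emph{weight generating function} and its content products by
\begin{equation}
\YY(z)=\langle Y_\lambda(z)\rangle_0,\qquad G(z)=\frac{\YY(z+m)\YY(z-m)}{\YY(z)^2},\qquad
r^G_\nu(z)=\prod_{(k,l)\in\nu}G(z+(k-l)m).
\end{equation}
As in \cite{Ha}, $r_\nu^G(z)$ is an eigenvalue of the central element $\prod_bG(z+m\mathcal J_b)$, where the $\mathcal J_b$ are the Jucys--Murphy elements of $S_{|\nu|}$. By Lemma~\ref{factor},
\[
\log\YY(z)=\sum_{i,k}\langle\kappa_{ik}\rangle_0\,(-\partial_z)^k\log[z-a_i].
\]
Hence (\ref{kappa}) gives, coefficientwise in $q$,
\begin{equation}
\Res_{a_k}z\,d\log\YY=a_k,\qquad \sum_k\Res_{a_k}z^2\,d\log\YY=\sum_ka_k^2-2DF_0(a,m).
\label{moments}
\end{equation}

For $t=(t_0,\dots,t_{r-1})$ put
\begin{equation}
T_t(z)=\prod_k[z-t_k],\qquad R_t(x,z)=\sum_{N\in\Zb}(-x)^Nq^{N(N-1)/2}\,T_t(z+Nm).
\label{curve}
\end{equation}
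Fix $m>0$ and small disjoint discs $\Delta_k$ of equal radius about the points $a_k^\circ$. Choose $\rho>0$ so small that $\rho|T_{a^\circ}(z+m)|<|T_{a^\circ}(z)|$ on their boundaries. For $(t,q)$ near $(a^\circ,0)$ and $|x|=\rho$, Rouch\'e's theorem shows that $R_t(x,\cdot)$ has exactly one zero $z_k(x)$ in $\Delta_k$. A bar will denote the mean over $|x|=\rho$. At $q=0$ the function $z_k$ is holomorphic in $|x|\le\rho$, so $\overline{z_k}=t_k$. The equations $\overline{z_k}=a_k$ therefore have a locally unique holomorphic solution $t=t(a,q)$.

\begin{proposition}
\label{spectral}
For $a$ near $a^\circ$ and $t=t(a,q)$,
\begin{equation}
2DF_0(a,m)=\sum_{k=0}^{r-1}\Big(a_k^2-\overline{z_k^2}\Big).
\label{matone}
\end{equation}
\end{proposition}

\begin{proof}
At $\ep_1=\ep_2=0$ the exponents of the tangent character of $\nu$ are $\pm m$ times its hook lengths, so $w'_\nu$ is regular there and equals $1$. Multiply the sum in Lemma~\ref{qq} by $q^n$, sum over $n$, divide by $\ZZ$ and apply Lemma~\ref{factor}. After factoring the resulting polynomial by Hensel's lemma, we obtain
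\[
\YY(z)\sum_\nu q^{|\nu|}r_\nu^G(z)=c\,T_t(z),
\]
with formal series $t_k=a_k+O(q)$ and $c=1+O(q)$ independent of $z$.

Put $g_n=q^n\YY(z+(n+1)m)/\YY(z+nm)$. Then
\begin{equation}
c\,R_t(x,z)=\YY(z)\prod_{n\ge0}(1-xg_n)\prod_{n<0}\big(1-(xg_n)^{-1}\big).
\label{product}
\end{equation}
To see this, label the terms on the right by Maya diagrams, that is, by pairs $(N,\nu)$. The vacuum of charge $N$ contributes $(-x)^Nq^{N(N-1)/2}\YY(z+Nm)$. Adding a box moves a particle from some position $n-1$ to $n$, which multiplies the term by $g_n/g_{n-1}=qG(z+nm)$. The diagram $\nu$ thus contributes the further factor $q^{|\nu|}r^G_\nu(z+Nm)$.

For $z\in\partial\Delta_k$ and $|x|=\rho$, the logarithm of each factor in the two products contains only positive or only negative powers of $x$. Hence $\overline{\partial_z\log R_t}=\partial_z\log\YY$. Integrating over $\partial\Delta_k$ gives $\overline{f(z_k)}=\Res_{a_k}f\,d\log\YY$ for every polynomial $f$. The first equation in (\ref{moments}) now identifies $t$ with the Taylor series of $t(a,q)$, and the second gives (\ref{matone}).
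\end{proof}

\subsection{The nodal curve and its deformations}

Let
\[
\theta(x)=\prod_{n\ge0}(1-p^nx)(1-p^{n+1}/x),\qquad\theta_\pm(x)=\theta(y^{\pm r/2}x),
\]
\[
\zeta(x)=-x\partial_x\log\theta(x),\qquad u_0(x)=\log\frac{\theta_-(x)}{\theta_+(x)}.
\]
From $\theta(px)=\theta(1/x)=-\theta(x)/x$ we get
\begin{equation}
\zeta(px)=-\zeta(1/x)=\zeta(x)+1,\qquad u_0(px)=-u_0(1/x)=u_0(x)+rm.
\label{quasi}
\end{equation}
For $1\le i\le r-1$, consider the \emph{node equation} $u_0(q^ix)-u_0(x)=im$, that is,
\begin{equation}
\theta_-(q^ix)\,\theta_+(x)=y^i\,\theta_+(q^ix)\,\theta_-(x).
\label{node}
\end{equation}
At $q=0$ it is linear in $x$. It therefore has a unique solution, holomorphic in $q$, of the form
\[
x_i=-\frac{\{i\}}{\{r-i\}}+O(q).
\]
By (\ref{quasi}), $x_{r-i}=1/x_i$, and so $\prod_ix_i=(-1)^{r-1}$. Put
\begin{gather}
x_i'=q^ix_i,\qquad h_i=y^{i/2}\frac{\theta_+(x_i')}{\theta_+(x_i)}=y^{-i/2}\frac{\theta_-(x_i')}{\theta_-(x_i)},\qquad V_i=(-x_i)^ih_i^r,\label{hi}\\
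P_{ij}(w)=\frac{\theta(q^iw)\,\theta(q^{r-j}w)}{\theta(w)\,\theta(q^{r+i-j}w)},\qquad i<j.
\end{gather}
We regard $F_0$ as a function of $\mu$ and the coordinates $s_i=a_{i-1}-a_i-\mu$. Under the substitution in (\ref{global}) these become the classes $s_i=\beta_i-K/2$.

\begin{proposition}
\label{derivs}
At $s=0$ and $\mu=m$, for $i<j$ in the first formula,
\[
\exp\frac{\partial^2F_0}{\partial s_i\partial s_j}=\frac{P_{ij}(x_i/x_j)}{P_{ij}(x_i/x_j)|_{q=0}},\qquad
\exp\frac{\partial^2F_0}{\partial s_i\partial\mu}=\frac{V_i}{V_i|_{q=0}}.
\]
\end{proposition}

\begin{proof}
We construct the curve of Proposition~\ref{spectral} over $\Lambda=\Cb[s_1,\dots,s_{r-1}]/(s_1^2,\dots,s_{r-1}^2)$. Holomorphic functions are evaluated at $\Lambda$-valued points by Taylor expansion. We take $\rho$ small, and then $|q|$ much smaller.

\smallskip
\emph{Position of the nodes.} For points $\hat x_i\equiv x_i$ modulo $s$, let
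\[
u_i(x)=\zeta(x/\hat x_i)-\zeta(q^{r-i}x/\hat x_i),\qquad u=u_0+\sum_{i=1}^{r-1}s_iu_i,\qquad u^{(i)}=u-s_iu_i.
\]
Define also
\begin{gather*}
W_i(x)=im\log(-x)+\int_{-rm/2}^{rm/2}\log\frac{\theta(q^ixe^v)}{\theta(xe^v)}\,dv,\\
\EE=\sum_is_iW_i(\hat x_i)+\sum_{i<j}s_is_j\log P_{ij}(\hat x_i/\hat x_j).
\end{gather*}
Differentiating and using (\ref{quasi}), we find
\[
\hat x_i\frac{\partial\EE}{\partial\hat x_i}=s_ib_i,\qquad b_i=im+u^{(i)}(\hat x_i)-u^{(i)}(q^i\hat x_i).
\]
Modulo $s$, the condition $b_i=0$ is the node equation, of which $x_i$ is a simple root. We let $\hat x$ be the unique solution of $b_1=\dots=b_{r-1}=0$. It is holomorphic in $q$ and is a critical point of $\EE$.

\smallskip
\emph{The curve.} Put $z_k(x)=u(q^kx)-km$ and
\[
R(x,z)=e^{-rz/2}\prod_{k=0}^{r-1}\theta_+(q^kx)\big(e^z-e^{z_k(x)}\big).
\]
By (\ref{quasi}), $e^{z_{k+r}}=e^{z_k}$, and so
\begin{equation}
R(qx,z+m)=-x^{-1}R(x,z).
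\label{Rquasi}
\end{equation}
We claim that $R$ is holomorphic in $x\in\Cb^*$ for $q\neq0$. The factors $\theta_+$ cancel the poles coming from $e^{u_0}$. By (\ref{Rquasi}) it remains to examine $x=x_i$, where only $z_0$ and $z_i$ are singular. There
\[
e^{z_0}=e^{\alpha}\big(1+s_i\zeta(x/\hat x_i)\big),\qquad e^{z_i}=e^{\alpha'}\big(1-s_i\zeta(x/\hat x_i)\big),
\]
with $\alpha,\alpha'$ regular. The product of these is regular because $s_i^2=0$. Their sum is regular because $s_i(\alpha-\alpha')$ takes the value $s_ib_i=0$ at $\hat x_i$. This proves the claim.

Comparing Laurent coefficients in (\ref{Rquasi}) shows that $R$ has the form (\ref{curve}), with $T_t$ replaced by $\overline R$. Now $\overline R$ is holomorphic in $q$, and at $q=s=0$ it is a nonzero multiple of $T_{a^\circ}$. Thus $R$ is a multiple of some $R_t$ with $t$ near $a^\circ$, and the $z_k$ are its zeros in the discs $\Delta_k$.

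For $|p|<|x|<1$ we have
\begin{equation}
\log\theta(x)=-\sum_{n\ne0}\frac{x^n}{n(1-p^n)}.
\label{fourier}
\end{equation}
Let $(k)\in\{0,\dots,r-1\}$ denote the residue of $k$ modulo $r$. On $|x|=\rho$ it follows that
\[
z_k=-km-\sum_{i\le k}s_i+\sum_{n\ne0}\frac{\gamma_{k,n}\,x^n}{1-p^n},\qquad
\gamma_{k,n}=q^{kn}\frac{[nrm]}n+\sum_is_i\hat x_i^{-n}\big(q^{kn}-q^{(k-i)n}\big).
\]
The means $a_k=\overline{z_k}$ satisfy $a_{k-1}-a_k=m+s_k$. By local uniqueness, $t=t(a,q)$.

\smallskip
\emph{The derivative $DF_0$.} Put $\pi_n=p^n/(1-p^n)^2$. Equation (\ref{matone}) becomes
\begin{equation}
DF_0=\frac12\sum_{n\ne0}\pi_n\sum_{k=0}^{r-1}\gamma_{k,n}\gamma_{k,-n}.
\label{parseval}
\end{equation}
For $0\le d<r$ let $e_d=(r-d)q^{dn}+d\,q^{dn-rn}$. Then $\sum_kq^{n((k+d)-(k+d'))}=e_{(d-d')}$, and the right side of (\ref{parseval}), minus its value at $s=0$, is
\[
\sum_is_i\sum_{n\ne0}\pi_n\frac{[nrm]}n\,\hat x_i^n\,(e_0-e_i)
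+\sum_{i<j}s_is_j\sum_{n\ne0}\pi_n\Big(\frac{\hat x_i}{\hat x_j}\Big)^n(e_0-e_i-e_{r-j}+e_{r+i-j}).
\]
On the other hand, (\ref{fourier}) gives $D\log\theta(q^dx)=-\sum_{n\ne0}\pi_ne_dx^n$ at fixed $x$. By analytic continuation this holds on any given compact subset of $\Cb^*$ when $q$ is small. The last display is therefore $q\,\partial\EE/\partial q$ at fixed $\hat x$. Since $\hat x$ is critical, it is also the total derivative $D\EE$. As $F_0$ vanishes at $q=0$,
\[
F_0-F_0|_{s=0}=\EE-\EE|_{q=0}\qquad\text{over }\Lambda.
\]

Because $W_i'(x_i)=0$, replacing $\hat x$ by $x$ changes $\EE$ only by terms of degree at least three in $s$. This gives the first formula, and shows that $\partial F_0/\partial s_i=W_i(x_i)-W_i(x_i)|_{q=0}$ at $s=0$. This holds for every $m>0$. Differentiating in $m$ and using $W_i'(x_i)=0$ again gives the second formula, since
\[
\frac{\partial W_i}{\partial m}(x_i)=i\log(-x_i)+\frac r2\log\frac{\theta_+(x_i')\theta_-(x_i')}{\theta_+(x_i)\theta_-(x_i)}=\log V_i.\qedhere
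\]
\end{proof}

\subsection{The blow-up relation}

For $n\in\Zb^r$ let $|n|=\sum_in_i$ and $Q(n)=\frac1{2r}\sum_{i<j}(n_i-n_j)^2$. Put
\[
\Theta_k=\sum_{|n|=k}q^{Q(n)}y^{\frac12\sum_{i<j}(n_i-n_j)},\qquad\eta=q^{1/24}\prod_{n\ge1}(1-q^n).
\]
The series $\ZZ$ is the generating function of the symmetrized equivariant $\chi_{-y}$-genera of moduli spaces of framed sheaves on $\Pb^2$. The blow-up formula for these genera, due to Kuhn, Leigh and Tanaka \cite{KLT}, reads after localization
\begin{multline}
\sum_{|n|=k}q^{Q(n)}\ell_n(\ep_1,\ep_2)\,\ZZ(\ep_1,\ep_2-\ep_1,a-\ep_1n)\,\ZZ(\ep_1-\ep_2,\ep_2,a-\ep_2n)\\
=q^{r/24}\eta^{-r}\,\Theta_k\,\ZZ(\ep_1,\ep_2,a).
\label{KLT}
\end{multline}
Here $\ell_n(\ep_1,\ep_2)=\eb(e^{-m}T)/\eb(T)$, where $T=\sum_{i\ne j}e^{a_{ij}}\big(\chi(\mathcal O)-\chi(\mathcal O((n_i-n_j)C))\big)$ is taken as a character and $C$ is the exceptional curve. At $\ep_1=\ep_2=0$ this factor equals
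\[
\ell_n=\prod_{i\ne j}\left(\frac{[a_{ij}-m]}{[a_{ij}]}\right)^{\binom{n_i-n_j}2}.
\]
Divide (\ref{KLT}) by $\ZZ$ and let $\ep_1,\ep_2\to0$. With $\partial_n=\sum_in_i\partial/\partial a_i$ and $\partial_\mu$ taken at fixed $a$, Taylor expansion of $F$ gives
\begin{equation}
e^{\Xi}\sum_{|n|=k}q^{Q(n)}\ell_n\exp\Big(-\tfrac12\partial_n^2F_0-\tfrac12\partial_n\partial_\mu F_0-\partial_nF_1\Big)=q^{r/24}\eta^{-r}\Theta_k.
\label{blow}
\end{equation}
The factor $e^\Xi$ is the limit of the term $n=0$, and does not depend on $k$.

\begin{lemma}
\label{F1}
The series $F_1$ is independent of $a$.
\end{lemma}

\begin{proof}
Denote the sum in (\ref{blow}) by $\Sigma_k(F_1)$. Substitute $(m,n)\mapsto(-m,-n)$. This preserves $\ell_n$ and the summands of the $\Theta_k$. Since $F_0$ and $F_1$ are even in $\mu$, it changes only the sign of the term $\partial_nF_1$. Hence
\[
\frac{\Sigma_1(F_1)}{\Sigma_0(F_1)}=\frac{\Theta_1}{\Theta_0}=\frac{\Sigma_1(-F_1)}{\Sigma_0(-F_1)}.
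\]
Suppose that $f$ is the first coefficient of $F_1$, as a series in $q$, which depends on $a$. The lowest terms of $\Sigma_0$ and $\Sigma_1$ come from $n=0$ and from the unit vectors, respectively. So
\[
\sum_i\ \prod_{j\ne i}\frac{[a_{ij}+m]}{[a_{ij}]}\ \frac{\partial f}{\partial a_i}=0.
\]
Let $g$ be the first Taylor coefficient of $f$ in $m$ which depends on $a$. Since $\sum_i\partial f/\partial a_i=0$, the next power of $m$ gives
\begin{equation}
\sum_{i<j}\coth(a_{ij}/2)\Big(\frac{\partial g}{\partial a_i}-\frac{\partial g}{\partial a_j}\Big)=0.
\label{pde}
\end{equation}

Here $g$ is a symmetric rational function of the $e^{a_i}$, homogeneous of degree zero. Its only possible poles for finite $a$ lie on $e^{a_i}=e^{a_j}$. A pole of order $d>0$ would give exactly one term in (\ref{pde}) with a pole of order $d+2$. Thus $g$ is a Laurent polynomial. Let $\exp\sum_i\gamma_ia_i$ be its lexicographically leading monomial, so that $\gamma_0\ge\dots\ge\gamma_{r-1}$. The leading term of (\ref{pde}) gives $\sum_{i<j}(\gamma_i-\gamma_j)=0$. Hence $\gamma=0$ and $g$ is constant, a contradiction.
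\end{proof}

\subsection{The universal series $B$ and $C_{ij}$}

For $I\subset\{1,\dots,r-1\}$ write $\|I\|=\sum_{i\in I}i$ and $C_I=\prod_{i\le j,\ i,j\in I}C_{ij}$. Together with (\ref{Zuniv}), the following theorem determines the vertical partition function in every rank.

\begin{theorem}
\label{main}
Let $r\ge2$. Let $x_i$ be the solutions of the node equations (\ref{node}), and let $x_i'$ and $h_i$ be as in (\ref{hi}). Then
\begin{align}
C_{ij}&=q^{ij/r}\,\frac{\theta(x_i'/x_j)\,\theta(x_i/x_j')}{\theta(x_i/x_j)\,\theta(x_i'/x_j')},\qquad i<j,\label{Cij}\\
C_{ii}&=(-1)^{i-1}q^{-i(r-i)/2r}\,h_i^{r-1}\prod_{j\ne i}\frac{\theta(x_i/x_j)}{\theta(x_i'/x_j)},\label{Cii}\\
B&=\frac{\eta^r}{\Theta_k}\sum_{\|I\|\equiv k\bmod r}C_I^{-1}\qquad\text{for every }k.\label{B}
\end{align}
\end{theorem}

The relation (\ref{B}) is the blow-up relation of \cite{GKL,AKL}. We include its derivation in order to fix the normalization.

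\begin{proof}
In (\ref{global}) we have $\mu=m+K/2$. By Lemma~\ref{F1} and $s_i^2=K^2/4$,
\[
\log\mathsf I_{S,L}=\sum_{i<j}\frac{\partial^2F_0}{\partial s_i\partial s_j}\,s_is_j+\frac12\sum_i\frac{\partial^2F_0}{\partial s_i\partial\mu}\,s_iK,
\]
up to universal multiples of $\chi$ and $K^2$. At $q=0$,
\[
P_{ij}(x_i/x_j)=\frac1{1-x_i/x_j}=\frac{\{j\}\{r-i\}}{\{r\}\{j-i\}},\qquad h_i=\frac{\{r-i\}}{\{r\}}.
\]
The denominators in Proposition~\ref{derivs} are therefore exactly the constants in Lemma~\ref{leading}. Now substitute
\[
s_is_j=\beta_i\beta_j-\tfrac12\beta_i^2-\tfrac12\beta_j^2+\tfrac14K^2,\qquad s_iK=\beta_i^2-\tfrac12K^2.
\]
With $C_{ji}=C_{ij}$, we obtain
\begin{equation}
C_{ij}=q^{-i(r-j)/r}P_{ij}(x_i/x_j),\qquad C_{ii}^2\prod_{j\ne i}C_{ij}=q^{-i(r-i)/2}V_i.
\label{square}
\end{equation}
The first equation is (\ref{Cij}), by the quasi-periodicity of $\theta$. Note that the right side of (\ref{Cij}) is symmetric in $i$ and $j$.

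Denote the right side of (\ref{Cii}) by $\widetilde C_i$. Its leading coefficient is positive, since $|x_j|$ increases with $j$ at $q=0$. It thus suffices to show that $\widetilde C_i$ satisfies the second equation in (\ref{square}). We have
\begin{equation}
\widetilde C_i^2\prod_{j\ne i}C_{ij}=q^{i(r-3)/2}h_i^{2r-2}M_i,\qquad
M_i=\prod_{j\ne i}\frac{\theta(x_i/x_j)\,\theta(x_i/x_j')}{\theta(x_i'/x_j)\,\theta(x_i'/x_j')}.
\label{Mi}
\end{equation}
Take $z_k(x)=u_0(q^kx)-km$. On $\Cb^*/p^{\Zb}$ the function $e^{z_k-z_0}-1$ has degree two, and its zeros are $x_k$ and $x_{r-k}'$. Comparing divisors gives
\[
\Psi(x):=\prod_{k=1}^{r-1}\big(e^{z_k-z_0}-1\big)=\mathrm{const}\cdot\prod_{j=1}^{r-1}\frac{\theta(x/x_j)\,\theta(x/x_j')}{\theta_-(x)\,\theta_+(q^{-j}x)}.
\]
Now $\Psi(q^ix)=\prod_{k\ne i}(e^{z_k-z_i}-1)$, with $0\le k<r$, and $z_0=z_i$ at $x_i$. So $\Psi(x)/\Psi(q^ix)\to-1$ as $x\to x_i$. We compute the same limit from the right side, using (\ref{hi}) and $\theta(q^{-i})=-q^{-i}\theta(q^i)$. The product $\prod_{j=0}^{r-1}\theta_+(q^{-j}x)$ is multiplied by $-q^{r-1}y^{-r/2}/x$ under $x\mapsto qx$. The result is
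\[
-1=-q^{-i}M_i\,h_i^{r-2}\,(-x_i)^{-i}\,q^{i(r-1)-i(i-1)/2}.
\]
Substitution into (\ref{Mi}) gives $q^{-i(r-i)/2}V_i$, which proves (\ref{Cii}).

Finally, put $a=a^\circ$ in (\ref{blow}). Then $\ell_n=0$ unless $n_{i-1}-n_i\in\{0,1\}$ for all $i$. The remaining $n$ correspond to the subsets $I=\{i:n_{i-1}-n_i=1\}$ with $\|I\|\equiv k\bmod r$. Let $\widehat S$ be the blow-up of a surface $S$ at a point, and take $L_i=n_iC$. Since $C^2=CK_{\widehat S}=-1$, equations (\ref{global}) and (\ref{defABC}) show that the summand in (\ref{blow}) is
\[
\frac{\mathsf N_L\,\mathsf I_{\widehat S,L}}{\mathsf N_0\,\mathsf I_{\widehat S,0}}=C_I^{-1},\qquad\text{while}\qquad
e^\Xi=\frac{\mathsf I_{\widehat S,0}}{\mathsf I_{S,0}}=q^{r/24}B^{-1}.
\]
This proves (\ref{B}).
\end{proof}

\section{Low ranks, the unrefined limit and modularity}
\label{examples}

For $r=2$ and $r=3$ the positions of the nodes can be eliminated from Theorem~\ref{main}, leaving only lattice theta functions. In general each position satisfies a quadratic equation over a field of modular functions. We show that the sum over Seiberg--Witten classes does not depend on the choice of roots.

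\subsection{Rank two}

Here $x_1=-1$. The Jacobi triple product turns (\ref{Cii}) and (\ref{B}) into
\[
C_{11}=q^{-1/4}y^{1/2}\frac{\theta(-qy)}{\theta(-y)}=\frac{\sum_{n\in\Zb}q^{n^2}y^n}{\sum_{n\in\Zb+1/2}q^{n^2}y^n}=\frac{\Theta_0}{\Theta_1},\qquad B=\frac{\eta^2}{\Theta_0}.
\]
This is the formula of \cite{VW,GK} proved in \cite{AKL}.

\subsection{Rank three (the G\"ottsche--Kool formula)}

For $r=3$, the series $\Theta_0$ and $\Theta_1=\Theta_2$ are the theta functions of the lattice $A_2$ and its nontrivial cosets. Let $\psi=\Theta_0/\Theta_1$, and let $\psi_1$ be its value at $y=1$. Let $\omega_\pm$ be the roots of
\begin{equation}
\omega^2-\psi(\psi+3\psi_1)\,\omega+\psi+3\psi_1=0,
\label{quadratic}
\end{equation}
where $\omega_-$ is the root vanishing at $q=0$. The following formula was conjectured in \cite{GK}.

\begin{theorem}
\label{rank3}
For $r=3$ and every surface with $H_1(S,\Zb)=0$ and $p_g(S)>0$,
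\[
\mathsf Z_{S,c_1}=A^\chi\Big(\frac{\eta^3}{\Theta_1}\Big)^{K^2}\sum_{\beta_1-\beta_2\equiv c_1\bmod3}\SW(\beta_1)\SW(\beta_2)\ \omega_+^{\beta_1\beta_2}\,\omega_-^{(K-\beta_1)(K-\beta_2)}.
\]
\end{theorem}

\begin{proof}
For $k$ modulo $3$ put
\[
X_k(t)=\sum_{\nu\in\Zb+k/3}t^\nu q^{3\nu(\nu-1)/2}=q^{k(k-3)/6}\,t^{k/3}\,\theta(-q^kt)\prod_{n\ge1}(1-p^n),
\]
and let $X_k^\pm=X_k(y^{\pm3/2}t)$. We first show that
\begin{equation}
\sum_kX_k^+X_k^-X_k^-=\psi\sum_kX_k^+X_{k+1}^-X_{k+2}^-.
\label{hesse}
\end{equation}
Replace the summation variables $(\nu_0,\nu_1,\nu_2)$ by $N=\sum_i\nu_i$ and $d=(\nu_0-\nu_1,\nu_1-\nu_2,\nu_2-\nu_0)$. The summand becomes
\[
(ty^{-1/2})^Nq^{N(N-3)/2}\cdot q^{(d_0^2+d_1^2+d_2^2)/2}\,y^{d_0-d_2}.
\]
In the left sum $(N,d)$ runs over $\Zb\times A_2$. In the right sum it runs over $\Zb\times\big(A_2+(-\frac13,-\frac13,\frac23)\big)$. This proves (\ref{hesse}). At $y=1$ it is the Hesse equation $X_0^3+X_1^3+X_2^3=3\psi_1X_0X_1X_2$.

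Now take $t=-x_1$. By (\ref{hi}), the two ratios $X_1^\pm/X_0^\pm$ have a common value $U$. By (\ref{square}),
\[
V:=U^3=q^{-1}V_1=C_{11}^2C_{12}.
\]
Let $W_\pm=X_2^\pm/X_0^\pm$. Their leading coefficients are positive and have ratio $y\ne1$. So $W_\pm$ are distinct roots of $W^3-3\psi_1UW+1+V$, and
\[
(W_++W_-)^2=W_+W_-+3\psi_1U,\qquad W_+W_-(W_++W_-)=1+V.
\]
Using the second equation, (\ref{hesse}) becomes $(W_+W_--\psi U)(W_++2W_-)=0$. Hence $W_+W_-=\psi U$, and
\begin{equation}
(1+V)^2=\psi^2(\psi+3\psi_1)\,V.
\label{Veq}
\end{equation}

Comparing (\ref{B}) for $k=0,1,2$ gives $C_{11}=C_{22}$ and $1+V^{-1}=\psi/C_{11}$. By (\ref{Veq}), the series $1/C_{11}$ and $V/C_{11}$ then have product $\psi+3\psi_1$ and sum $\psi(\psi+3\psi_1)$. They are therefore $\omega_-$ and $\omega_+$. Thus
\[
C_{11}=C_{22}=\omega_-^{-1},\qquad C_{12}=\omega_+\omega_-,\qquad B=\eta^3\omega_-/\Theta_1,
\]
and the theorem follows from (\ref{Zuniv}) and (\ref{sw}).
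\end{proof}

\subsection{Modularity in all ranks ($y=1$)}

After division by $m$, the equation $u_0(q^ix)-u_0(x)=im$ extends to $m=0$, where it becomes
\begin{equation}
\zeta(q^ix)-\zeta(x)=i/r.
\label{node1}
\end{equation}
Its root $x_i=-i/(r-i)+O(q)$ is still simple. So Theorem~\ref{main} holds at $y=1$, with $h_i=\theta(x_i')/\theta(x_i)$. On $E=\Cb^*/p^{\Zb}$, equation (\ref{node1}) has the two solutions $x_i$ and $x_{r-i}'$. They are the zeros of the logarithmic differential of the elliptic function $x^i\theta(q^ix)^r/\theta(x)^r$, whose divisor is supported at torsion points.

Put $q=e^{2\pi\sqrt{-1}\,\tau}$. Let $\KK$ be the field of meromorphic modular functions of $\tau$, of arbitrary congruence level and with complex coefficients.

\begin{theorem}
\label{modular}
Let $r\ge2$, $H_1(S,\Zb)=0$ and $p_g(S)>0$. At $y=1$ we have $\eta^{e(S)}\mathsf Z_{S,c_1}\in\KK$ for every $c_1$. That is, $\mathsf Z_{S,c_1}$ is a meromorphic modular form of weight $-e(S)/2$ for a congruence subgroup, with the multiplier of $\eta^{-e(S)}$.
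\end{theorem}

\begin{proof}
Put $C_0=\sum_{\|J\|\equiv0}C_J^{-1}$. The quotients $\eta(p)/\eta(q)$ and $\Theta_0/\eta^{r-1}$ belong to $\KK$, and $e(S)=12\chi-K^2$. By (\ref{Zuniv}) and (\ref{B}), it suffices to show that $\KK$ contains
\[
\Phi=\sum_\beta t_\beta\prod_i\SW(\beta_i),\qquad t_\beta=C_0^{K^2}\prod_{i\le j}C_{ij}^{\beta_i\beta_j}.
\]

For $w\in(\Cb^*)^{r-1}$ with $\prod_iw_i=(-1)^{r-1}q^k$, $k\in\Zb$, define
\[
\DD(w)=(-1)^kq^{k(k-r)/2r}\,p^{r(r-1)/24}\,\frac{\prod_i\theta(w_i)^{r-1}}{\prod_{i<j}w_j\,\theta(w_i/w_j)}.
\]
The functional equations of $\theta$ show that $\DD$ is antisymmetric and invariant under $w_i\mapsto pw_i$. It is thus a rational function on a finite union of torsion translates of an abelian subvariety of $E^{r-1}$. Let $x^I$ be obtained from $x=(x_1,\dots,x_{r-1})$ by replacing $x_i$ with $x_i'$ for $i\in I$. Making these replacements one at a time, we see from (\ref{Cij}) and (\ref{Cii}) that
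\begin{equation}
C_I=(-1)^{|I|}\,\DD(x^I)/\DD(x).
\label{CI}
\end{equation}

The curve $E$ has a model over $\KK$ on which all torsion points are rational. The divisor of $\DD$ is defined over $\KK$. So on each component, $\DD$ is a constant multiple of a function defined over $\KK$. To find the constant, evaluate at a torsion point outside the divisor. There $w_i$ is a root of unity times $p^{t_i}$, with $t_i\in\Qb$ and $\sum_it_i=k/r$. The Siegel function $p^{(t_i^2-t_i+1/6)/2}\theta(w_i)$ belongs to $\KK$ \cite{KL}, and likewise for $w_i/w_j$. With $t_{ij}=t_i-t_j$ we have
\[
\frac{r-1}2\sum_i(t_i^2-t_i)-\frac12\sum_{i<j}(t_{ij}^2-t_{ij})=\frac{k(k-r)}{2r^2}-\sum_{i<j}t_j.
\]
Hence $\DD(w)$ is a root of unity times a quotient of Siegel functions, and $\DD$ is defined over $\KK$.

Equation (\ref{node1}) is also defined over $\KK$, so the points $x_i\in E$ are algebraic over $\KK$. Let $g\in\mathrm{Gal}(\overline\KK/\KK)$. It fixes $x_i$ or sends it to $x'_{r-i}$. Let $\Sigma$ be the set of $i$ for which the latter happens. Since $x_{r-i}=1/x_i$, and $x_{r/2}=-1$ when $r$ is even, $\Sigma$ is a union of two-element sets $\{i,r-i\}$. For $i\in\Sigma$ we also have $g(x_i')=x_{r-i}$.

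Given $I$, let $I^*$ agree with $I$ outside $\Sigma$, and for $i\in\Sigma$ let $r-i\in I^*$ if and only if $i\notin I$. Then $|I^*|\equiv|I|\bmod2$ and $\|I^*\|\equiv\|I\|\bmod r$. Moreover, $g(x^I)$ is obtained from $x^{I^*}$ by a permutation which does not depend on $I$. By (\ref{CI}),
\begin{equation}
g(C_0C_I)=C_0C_{I^*}\qquad\text{for all }I.
\label{galois}
\end{equation}
If $b$ is the indicator vector of $I$, then $C_0C_I=C_0\prod_{i\le j}C_{ij}^{b_ib_j}$, and these values determine $C_0$ and the $C_{ij}$. So (\ref{galois}) says that their images under $g$ are obtained by substituting $b_{r-i}\mapsto1-b_i$ for $i\in\Sigma$ and reducing by $b_i^2=b_i$. The same calculation, with $\beta_i^2=\beta_iK$ in place of $b_i^2=b_i$, gives
\[
g(t_\beta)=t_{\beta^*},\qquad\beta^*_{r-i}=K-\beta_i\quad(i\in\Sigma),\qquad\beta_i^*=\beta_i\quad(i\notin\Sigma).
\]
The involution $\beta\mapsto\beta^*$ preserves $\sum_ii\beta_i$ modulo $r$. Since $|\Sigma|$ is even, it preserves $\prod_i\SW(\beta_i)$ by (\ref{sw}). Thus $g(\Phi)=\Phi$ for every $g$, and $\Phi\in\KK$.
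\end{proof}

\end{document}
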